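\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bM}{\mathbf{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{qe}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The volume gap in Euclidean balls]{The volume gap for free boundary minimal hypersurfaces in Euclidean balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To every non-flat free boundary minimal hypersurface $\Sigma$ in the unit ball $\B^{n+1}$ we attach an $(n+4)$-parameter canonical family that sweeps out the round sphere $\Sp^{n+2}$ with volumes at most $2\pi|\Sigma|$. Combining it with the Solomon--Yau theorem, we prove that a free boundary minimal hypersurface, possibly singular, either is an equatorial disk or has more than $\sqrt2$ times the volume of one. The constant $\sqrt2$ is the best one valid in all dimensions. More precisely, the least volume ratio is $3/2$ in $\B^3$ and $\B^4$, and is $\sqrt2\,(1+\frac1{4n}+O(n^{-2}))$ in $\B^{n+1}$.
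\end{abstract}

\section{Introduction}

The theory of free boundary minimal hypersurfaces in the unit ball $\B^{n+1}$ runs parallel to that of closed minimal hypersurfaces in the round sphere, with equatorial disks in the place of equators. Fraser--Schoen \cite{FS} for $n=2$, and Brendle \cite{Br} in general, proved that these disks have the least volume. Ketover \cite[Proposition 2.1]{Ke} and Barbosa--Viana \cite{BV} showed that this least value is isolated. Their results leave open how large the gap above it is, and how the gap behaves as the dimension grows.

In the sphere the gap is now known. For $m\ge2$, let
\[
c_m=\frac{1}{|\Sp^m|}\min_{1\le k<m}\left|\Sp^k\Big(\sqrt{\tfrac km}\Big)\times\Sp^{m-k}\Big(\sqrt{\tfrac{m-k}m}\Big)\right|
\]
be the least volume ratio of a minimal Clifford hypersurface. Solomon and Yau conjectured that every closed minimal hypersurface of $\Sp^{m+1}$ other than an equator has volume at least $c_m|\Sp^m|$. This was proved for $m=2$ by Marques--Neves \cite{MN14}, and in all dimensions in a recent preprint of OpenAI \cite{OAI}. The numbers $c_m$ decrease to $\sqrt2$. Ilmanen--White \cite{IW} had earlier identified this constant as the sharp dimension-free density bound for topologically nontrivial area-minimizing cones (see also Bernstein--Wang \cite{BW}).

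The cone over a Clifford hypersurface has free boundary in the ball, so no ratio larger than $\sqrt2$ can be a lower bound in all dimensions there. The Solomon--Yau theorem does not, however, apply directly to other free boundary hypersurfaces. Their reflections across the unit sphere are not minimal, and in general their boundaries are not minimal in the sphere.

A precedent for our construction is the free boundary canonical family of Ko--Shao \cite{KS}. They move a surface in $\B^3$ by the conformal group, transplant it to a round hemisphere, and take parallel surfaces there. At the boundary of the parameter space the family degenerates to round caps. For an antipodally symmetric annulus, it closes up to a sweepout parametrized by $\RP^4$. For a particular annulus, they show by an index classification that the Simon--Smith width is the area of the critical catenoid. (The catenoid has since been shown to be the only embedded free boundary minimal annulus by Parise--Zhu \cite{PZ}.) The areas in their family are not estimated.

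We carry out a construction of this kind in every dimension, starting from an arbitrary non-flat free boundary minimal hypersurface, and with a volume bound. The family lives in a round sphere one dimension larger than the ball.

\begin{thm}\label{thm:family}
Let $n\ge2$, and let $\Sigma\subset\overline{\B^{n+1}}$ be a compact, smooth, properly embedded free boundary minimal hypersurface which is not an equatorial disk. Then there is an $(n+4)$-sweepout
\[
\Phi_\Sigma:\RP^{n+4}\to\cZ_{n+1}(\Sp^{n+2};\Z_2)
\]
with no concentration of mass such that $\bM(\Phi_\Sigma(\xi))\le2\pi|\Sigma|$ for every $\xi\in\RP^{n+4}$.
\end{thm}

The factor $2\pi$ is the natural one, because $|\Sp^{n+1}|=2\pi|\B^n|$. No symmetry or topological assumption is made on $\Sigma$.

We state the volume gap for singular hypersurfaces as well. By a \emph{free boundary varifold} we mean an integral $n$-varifold supported in $\overline{\B^{n+1}}$ whose first variation vanishes on all vector fields tangent to $\partial\B^{n+1}$. We call it \emph{non-flat} if it is neither zero nor an equatorial disk of multiplicity one. Set
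\[
\mu_n=\inf\left\{\frac{\|V\|(\overline{\B^{n+1}})}{|\B^n|}:V\text{ is a non-flat free boundary varifold}\right\}.
\]
Three half-disks meeting at angles $2\pi/3$ have ratio $3/2=c_4$. Accordingly, we put
\[
\theta_m=\tfrac32\quad(0\le m\le4),\qquad\theta_m=c_m\quad(m\ge4).
\]

\begin{thm}\label{thm:bounds}
For every $n\ge2$,
\[
\theta_{n+1}\le\mu_n\le\theta_{n-1}.
\]
In particular, $\mu_2=\mu_3=3/2$.
\end{thm}

In $\B^8$, for example, this reads $1.458<\frac{35}{24}\le\mu_7\le\frac{15\pi}{32}<1.473$, and the upper bound is the density of the Simons cone. As $n\to\infty$ the two bounds agree to first order, and we obtain the sharp dimension-free gap.

\begin{thm}\label{thm:sqrt2}
We have $\mu_n>\sqrt2$ for every $n\ge2$, and
\[
\mu_n=\sqrt2\left(1+\frac1{4n}+O(n^{-2})\right)\qquad\text{as }n\to\infty.
\]
Thus $\sqrt2$ is the largest lower bound that holds in all dimensions. In particular, every compact immersed free boundary minimal hypersurface $\Sigma$ in $\B^{n+1}$ whose image is not an equatorial disk satisfies
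\[
|\Sigma|>\sqrt2\,|\B^n|\qquad\text{and}\qquad|\partial\Sigma|>\sqrt2\,|\Sp^{n-1}|.
\]
\end{thm}

Theorems \ref{thm:bounds} and \ref{thm:sqrt2} use the main theorem of the preprint \cite{OAI}, stated below as Theorem \ref{thm:SY}. Theorem \ref{thm:family} does not.

\subsection{Main ideas}
Our scheme resembles that of \cite{KS}. We transplant parallel hypersurfaces to a round model, extend the family to the boundary of the parameter space, and glue that boundary antipodally. The width is then supplied by an index classification, which here is contained in the proof of the Solomon--Yau theorem. Two ingredients are needed in order to control volumes.

\subsubsection{Canonical family}
First, we use Lorentz boosts of the graph of the signed distance function. This device, together with the bound on a determinant by its trace that makes it effective, comes from \cite{OAI}, where it is applied to cones over closed hypersurfaces. It is compatible with the free boundary condition for the following reason. The normal lines of $\Sigma$ along $\partial\Sigma$ lift to rulings of the Lorentz invariant hyperboloid $|X|^2-T^2=1$. Consequently, the part of the graph inside the hyperboloid is covered by lifted normal lines of $\Sigma$ itself.

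Second, we use the Archimedes projection
\[
\Sp^{n+2}\to\overline{\B^{n+1}},\qquad(X,Y)\mapsto X,\qquad Y\in\R^2.
\]
Akopyan--Karasev \cite{AK} used such projections to estimate waists of balls. Merely pulling back a family from the ball would leave us two parameters short of what is needed in $\Sp^{n+2}$. We therefore also boost in the two $Y$-directions. The main new point is that the volume bound survives. Over each point of $\Sigma$ the boosted hypersurface has at most a round circle, and the radius of this circle cancels from the Jacobian (Proposition \ref{prop:volume}).

\subsubsection{Boundary blow-up}
The boundary of a non-flat $\Sigma$ lies in no closed hemisphere. This forces the family to converge, at a boundary parameter $(v,t)$, to the round sphere $\{\langle v,z\rangle+t=0\}$. The limit does not depend on $\Sigma$ or on the direction of approach. It is unchanged under $(v,t)\mapsto(-v,-t)$, so the parameter space closes up to $\RP^{n+4}$.

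\subsubsection{Singular hypersurfaces}
A variant of Brendle's vector field \cite{Br} bounds every density of a free boundary varifold by its volume ratio. A varifold whose ratio is less than $\theta_{n-1}$ is therefore smooth, and Theorem \ref{thm:family} applies to it.

\subsection{Discussion}
\subsubsection{The exact value in a fixed dimension}
We do not determine $\mu_n$ for any fixed $n\ge4$. The cones that give our upper bound are stable for variations fixing the boundary when $n\ge7$, which suggests the following question.

\begin{qe}
Is $\mu_n=c_{n-1}$ for every $n\ge7$?
\end{qe}

\subsubsection{Smooth hypersurfaces}
The examples showing that $\sqrt2$ is optimal have an isolated singularity. We do not know whether smooth hypersurfaces obey a larger dimension-free bound. For $n=2$, the critical catenoid is expected to be the smooth minimizer; see \cite[Open question 10]{LiM} and \cite{KS}.

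\subsection{Organization}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:width} derives from them a lower bound for a width of the sphere. In Section \ref{sec:family} we define the canonical family and prove Theorem \ref{thm:family}, postponing the volume estimates to Section \ref{sec:volume} and the continuity to Section \ref{sec:blowup}. Theorems \ref{thm:bounds} and \ref{thm:sqrt2} are proved in Section \ref{sec:gap}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{itemize}
\item $\B^k\subset\R^k$ is the open unit ball and $\Sp^k\subset\R^{k+1}$ is the unit sphere. The volume of a manifold $M$ is $|M|$.
\item $\mathcal C(\Sp^{m+1})$ is the space of sets of finite perimeter, with the $L^1$ topology.
\item $\cZ_m(\Sp^{m+1};\Z_2)$ is the space of mod $2$ flat $m$-cycles, with the flat topology, and $\bM$ is the mass. For $E\in\mathcal C(\Sp^{m+1})$, $\partial[E]$ is its boundary cycle, whose mass is the perimeter of $E$.
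\item $\|V\|$ is the weight measure of a varifold $V$, and $\Theta(V,y)$ is its density at $y$.
\item $\dv_PW$ is the divergence of a vector field $W$ along an $n$-plane $P$. We also write $P$ for the orthogonal projection onto this plane.
\end{itemize}

\subsection{Closed minimal hypersurfaces of the sphere}

\begin{thm}[{\cite[Theorem 1.1]{OAI}}]\label{thm:SY}
Let $m\ge2$. A minimal immersion of a closed connected $m$-manifold into $\Sp^{m+1}$ whose image is not totally geodesic has volume at least $c_m|\Sp^m|$.
\end{thm}

\begin{lem}\label{lem:cm}
The sequence $c_m$ is strictly decreasing, $c_4=3/2$, and
\[
c_m=\sqrt2\left(1+\frac1{4m}+O(m^{-2})\right).
\]
In particular, $\theta_m$ is nonincreasing, $\theta_m>\sqrt2$, and $\theta_m=\min\{3/2,c_m\}$ for $m\ge2$.
\end{lem}

\begin{proof}
Put $h_j=|\Sp^j|(j/2\pi e)^{j/2}$, so that $c_m=\min_kh_kh_{m-k}/h_m$. It is shown in \cite[\S2]{OAI} that $\log h_j$ is strictly convex in $j$, and that $c_m$ is strictly decreasing. By convexity the minimum is attained at $k=\lfloor m/2\rfloor$, which gives $c_4=3/2$. Stirling's formula gives $\log h_j=\frac12\log2+\frac1{12j}+O(j^{-3})$. Hence $\log c_m=\frac12\log2+\frac1{4m}+O(m^{-3})$.
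\end{proof}

\subsection{Free boundary varifolds}
For a free boundary varifold $V$, we put $\Theta^*(V,y)=\Theta(V,y)$ if $|y|<1$, and $\Theta^*(V,y)=2\Theta(V,y)$ if $|y|=1$. The next statement combines the monotonicity, compactness and regularity theorems of Allard \cite{Al} with their free boundary versions, due to Gr\"uter--Jost \cite{GJ} (see also \cite{DM}).

\begin{thm}\label{thm:allard}
Let $V$ be a free boundary varifold and $y\in\spt\|V\|$. Then $\Theta(V,y)$ exists, and $V$ has a tangent cone $C$ at $y$. Let $C^*=C$ if $|y|<1$. If $|y|=1$, let $C^*$ be the sum of $C$ and its reflection in $y^\perp$. Then:
\begin{enumerate}
\item $C^*$ is a nonzero stationary integral cone of density $\Theta^*(V,y)$.
\item If $C^*$ is a hyperplane of multiplicity one, then near $y$ the varifold $V$ is a smooth properly embedded minimal hypersurface of multiplicity one. If $|y|=1$, it meets the sphere orthogonally along its boundary.
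\end{enumerate}
\end{thm}

\subsection{Almgren--Pitts min-max theory}
The map $E\mapsto\partial[E]$ is a double covering of $\cZ_m(\Sp^{m+1};\Z_2)$, and its deck transformation is complementation \cite[\S5]{MN21}. Let $\bar\lambda$ be the class of this covering in the first cohomology with $\Z_2$ coefficients.

A continuous map $\Phi$ from a finite complex to $\cZ_m(\Sp^{m+1};\Z_2)$ is a \emph{$p$-sweepout} if $\Phi^*\bar\lambda^p\ne0$. It has \emph{no concentration of mass} if $\sup_{\xi,z}\|\Phi(\xi)\|(B_r(z))\to0$ as $r\to0$. The \emph{$p$-width} $\omega_p(\Sp^{m+1})$ is the infimum of $\sup_\xi\bM(\Phi(\xi))$ over all $p$-sweepouts with no concentration of mass \cite{MN17}. We need the following outcome of the theory of Almgren and Pitts \cite{Pi}, as developed in \cite{MN17}. It is stated in all dimensions, together with further conclusions, by Y.~Li \cite{LiY}.

\begin{thm}\label{thm:minmax}
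For $m\ge2$ and $p\ge1$, the width $\omega_p(\Sp^{m+1})$ is the mass of a stationary integral $m$-varifold in $\Sp^{m+1}$.
\end{thm}

\section{Lower bound on $\omega_{m+3}(\Sp^{m+1})$}\label{sec:width}

The two statements of this section are consequences of Theorem \ref{thm:SY}, and the arguments follow \cite{OAI}. We include them in the form that we need.

\begin{lem}\label{lem:cones}
Let $m\ge0$, and let $C$ be a nonzero stationary integral cone of dimension $m+1$ in $\R^{m+2}$. If $\Theta(C,0)<\theta_m$, then $C$ is a hyperplane of multiplicity one.
\end{lem}

\begin{proof}
We use induction on $m$. If $m=0$, then $C$ consists of at most two rays, counted with multiplicity. Stationarity makes it a line.

Let $m\ge1$. A tangent cone to $C$ at a point $y\ne0$ of its support splits off a line. Its density is at most $\Theta(C,0)<\theta_m\le\theta_{m-1}$; see \cite{Si}. By induction it is a hyperplane of multiplicity one. By Allard's theorem, the link of $C$ is therefore a closed, smooth, embedded minimal hypersurface of $\Sp^{m+1}$, with multiplicity one. Each component contributes at least $1$ to $\Theta(C,0)<2$, so the link is connected. If $m=1$, it is a great circle. If $m\ge2$, its volume is less than $c_m|\Sp^m|$, so it is an equator by Theorem \ref{thm:SY}.
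\end{proof}

\begin{prop}\label{prop:width}
For $m\ge2$ we have $\omega_{m+3}(\Sp^{m+1})\ge\theta_m|\Sp^m|$.
\end{prop}

\begin{proof}
For $E\in\mathcal C(\Sp^{m+1})$, set
\[
g(E)=\left(|E|-\tfrac12|\Sp^{m+1}|,\ \int_Ez\,dz\right)\in\R^{m+3}.
\]
The map $g$ is continuous and changes sign under complementation. Given an $(m+3)$-sweepout $\Phi$, it therefore defines a section of the sum of $m+3$ copies of the line bundle with class $\Phi^*\bar\lambda$. The top Stiefel--Whitney class of this sum is $\Phi^*\bar\lambda^{m+3}\ne0$. So $\Phi$ passes through the boundary of some $E$ with $g(E)=0$.

By compactness and lower semicontinuity, the perimeter attains its minimum on $\{g=0\}$. A minimizer has half of the total volume and is not a hemisphere. By the equality case of the spherical isoperimetric inequality (see \cite{BDF}), its perimeter exceeds $|\Sp^m|$. Hence $\omega_{m+3}(\Sp^{m+1})>|\Sp^m|$.

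The cone over the varifold in Theorem \ref{thm:minmax} is stationary and integral, with density $\omega_{m+3}(\Sp^{m+1})/|\Sp^m|>1$. By Lemma \ref{lem:cones}, this density is at least $\theta_m$.
\end{proof}

\section{$(n+4)$-parameter canonical family of hypersurfaces}\label{sec:family}

In Sections \ref{sec:family}--\ref{sec:blowup}, $\Sigma$ is as in Theorem \ref{thm:family}.

\subsection{Notation and definitions}
As in \cite{EWW}, we extend $\Sigma$ by its exterior cone:
\[
\widehat\Sigma=\Sigma\cup\{\rho p:p\in\partial\Sigma,\ \rho\ge1\}.
\]
Since $\Sigma$ meets the sphere orthogonally, $\widehat\Sigma$ is a properly embedded $C^1$ hypersurface of $\R^{n+1}$ without boundary. It is therefore the common boundary of two disjoint open sets that fill its complement. We use the following notation.
\begin{itemize}
\item $d:\R^{n+1}\to\R$ is the signed distance to $\widehat\Sigma$, positive on one of these sets and negative on the other.
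\item $\nu$ is the unit normal of $\widehat\Sigma$ pointing into $\{d>0\}$. We have
\begin{equation}\label{eq:radial}
\langle p,\nu(p)\rangle=0\qquad\text{for }p\in\widehat\Sigma\text{ with }|p|\ge1.
\end{equation}
\item $A=D\nu$ is the shape operator of $\Sigma$. Minimality says that $\operatorname{tr}A=0$.
\item Points of the Minkowski space $\R^{n+3,1}$ are written $(Z,T)=(X,Y,T)$, with $X\in\R^{n+1}$ and $Y\in\R^2$. The quadratic form is $|Z|^2-T^2$.
\item For $v=(v',v'')\in\B^{n+3}$, with $v'\in\R^{n+1}$ and $v''\in\R^2$, we put $\gamma=(1-|v|^2)^{-1/2}$ and
\[
L_v(Z,T)=\Big(Z+\frac{\gamma^2}{1+\gamma}\langle v,Z\rangle v+\gamma Tv,\ \ \gamma\big(T+\langle v,Z\rangle\big)\Big).
\]
The boost $L_v$ is a linear isometry of $\R^{n+3,1}$ with inverse $L_{-v}$.
\item $Q=\overline{\B^{n+3}}\times[-1,1]$ is the parameter space. For $|t|<1$ we put $R=(1-t^2)^{-1/2}$.
\end{itemize}

\subsection{Canonical family}
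Let $(v,t)$ be an interior point of $Q$. To $z\in\Sp^{n+2}$ we assign the point
\begin{equation}\label{eq:point}
(X,Y,T)=L_v(Rz,Rt).
\end{equation}
It satisfies
\begin{equation}\label{eq:identities}
|X|^2+|Y|^2-T^2=1,\qquad T=\gamma R\big(\langle v,z\rangle+t\big).
\end{equation}
We define
\[
E_{v,t}=\{z\in\Sp^{n+2}:d(X)<T\},\qquad\Gamma_{v,t}=\{z\in\Sp^{n+2}:d(X)=T\}.
\]
Thus $\Gamma_{0,0}$ is the preimage of $\Sigma$ under the Archimedes projection. Likewise, $\Gamma_{0,t}$ is the preimage of a rescaled parallel hypersurface of $\widehat\Sigma$. For $(v,t)\in\partial Q$ we define
\begin{equation}\label{eq:bdry}
E_{v,t}=\{z\in\Sp^{n+2}:\langle v,z\rangle+t>0\}.
\end{equation}

The next two propositions are proved in Section \ref{sec:volume}, and the third in Section \ref{sec:blowup}.

\begin{prop}\label{prop:volume}
For every interior point $(v,t)$ of $Q$,
\[
\cH^{n+1}(\Gamma_{v,t})\le2\pi(1-t^2)^{n/2}\,|\Sigma|.
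\]
\end{prop}

\begin{prop}\label{prop:noconc}
There is a constant $C=C(\Sigma)$ such that $\cH^{n+1}(\Gamma_{v,t}\cap B_r(z))\le Cr^{n+1}$ for all interior points $(v,t)$ of $Q$, all $z\in\Sp^{n+2}$ and all $r>0$.
\end{prop}

\begin{prop}\label{prop:cont}
The map $(v,t)\mapsto E_{v,t}$ is continuous on $Q$ in the $L^1$ topology.
\end{prop}

\subsection{Construction of the sweepout}

\begin{proof}[Proof of Theorem \ref{thm:family}]
For an interior parameter, the topological boundary of $E_{v,t}$ lies in $\Gamma_{v,t}$. By Proposition \ref{prop:volume}, $E_{v,t}$ has finite perimeter \cite[Proposition 3.62]{AFP}. By De Giorgi's structure theorem, its perimeter measure is bounded by the restriction of $\cH^{n+1}$ to $\Gamma_{v,t}$. So its perimeter is at most $2\pi|\Sigma|$. The same bound holds on $\partial Q$, by Proposition \ref{prop:cont} and lower semicontinuity.

For $(v,t)\in\partial Q$, the sets $E_{v,t}$ and $E_{-v,-t}$ are complementary up to a null set, by \eqref{eq:bdry}. They have the same mod $2$ boundary. The quotient of $Q$ by the antipodal map of $\partial Q$ is $\RP^{n+4}$. Hence
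\[
\Phi_\Sigma([v,t])=\partial[E_{v,t}]
\]
is a well-defined map on $\RP^{n+4}$, continuous by Proposition \ref{prop:cont}. It has no concentration of mass, by Proposition \ref{prop:noconc} and because the remaining cycles are round spheres or zero.

The segment $\{0\}\times[-1,1]$ projects to a loop in $\RP^{n+4}$. Along it, $E_{0,t}$ moves continuously from $\emptyset$ to $\Sp^{n+2}$. So $\Phi_\Sigma^*\bar\lambda$ is nonzero. It is therefore the generator of $H^1(\RP^{n+4};\Z_2)$, and $\Phi_\Sigma^*\bar\lambda^{n+4}\ne0$.
\end{proof}

\section{Volume of the hypersurfaces in the canonical family}\label{sec:volume}

\subsection{Nearest points}
The free boundary condition enters the volume estimate through the following lemma.

\begin{lem}\label{lem:nearest}
Suppose that $X\in\R^{n+1}$ and $T=d(X)$ satisfy $|X|^2-T^2\le1$. Then there is a point $p\in\Sigma$ such that
\[
X=p+T\nu(p)\qquad\text{and}\qquad I+TA_p\ge0.
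\]
\end{lem}

\begin{proof}
Let $p$ be a point of $\widehat\Sigma$ nearest to $X$. Since $\widehat\Sigma$ is $C^1$ and has no boundary, $X=p+T\nu(p)$. If $|p|>1$, then \eqref{eq:radial} gives $|X|^2-T^2=|p|^2>1$, contrary to the hypothesis. So $p\in\Sigma$.

The function $q\mapsto\frac12|X-q|^2$ on $\Sigma$ has a minimum at $p$, with vanishing gradient and with Hessian $I+TA_p$. The Hessian is therefore nonnegative. This also holds if $p\in\partial\Sigma$, since a quadratic form that is nonnegative on a half-space is nonnegative everywhere.
\end{proof}

\subsection{The Jacobian estimate}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Fix $(v,t)$ and put $b=Rt/\gamma$. The boost $L_v$ maps the hyperplane $\{T=Rt\}$ onto
\[
\Pi=\{(Z,T):T=\langle v,Z\rangle+b\}.
\]

\textbf{Step 1. A parametrization.} For $(p,Y)\in\Sigma\times\R^2$, set
\[
s=s(p,Y)=\frac{\langle v',p\rangle+\langle v'',Y\rangle+b}{1-\langle v',\nu(p)\rangle}.
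\]
The denominator is positive because $|v'|<1$. This $s$ is the unique number for which $(p+s\nu(p),Y,s)$ lies in $\Pi$. We can therefore define a smooth map $f:\Sigma\times\R^2\to\R^{n+3}$ by
\begin{equation}\label{eq:f}
L_{-v}\big(p+s\nu(p),\,Y,\,s\big)=\big(f(p,Y),\,Rt\big).
\end{equation}
The differential of $(p+s\nu,Y,s)$ is $\big((I+sA)\,dp+\nu\,ds,\ dY,\ ds\big)$. In its Minkowski square, the two terms $ds^2$ cancel. Since $L_{-v}$ is an isometry and $Rt$ is constant,
\[
|df|^2=|(I+sA)\,dp|^2+|dY|^2.
\]
Hence the $(n+2)$-dimensional Jacobian of $f$ is
\begin{equation}\label{eq:Jf}
J_{n+2}f=|\det(I+sA)|.
\end{equation}

Taking Minkowski squares in \eqref{eq:f}, and using $R^2t^2=R^2-1$, we find
\[
|f|^2=R^2-1+|p|^2+2s\langle p,\nu(p)\rangle+|Y|^2.
\]
For fixed $p$, the function $s$ is affine in $Y$. Completing the square gives smooth maps $Y_0:\Sigma\to\R^2$ and $\varrho:\Sigma\to\R$ such that
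\begin{equation}\label{eq:square}
|f(p,Y)|^2=R^2+|Y-Y_0(p)|^2-\varrho(p).
\end{equation}

\textbf{Step 2. Covering $\Gamma_{v,t}$.} Let $z\in\Gamma_{v,t}$, and let $(X,Y,T)\in\Pi$ be given by \eqref{eq:point}. Then $d(X)=T$, and $|X|^2-T^2=1-|Y|^2\le1$ by \eqref{eq:identities}. Let $p\in\Sigma$ be given by Lemma \ref{lem:nearest}. By the uniqueness of $s$, we have $T=s(p,Y)$. Therefore
\begin{equation}\label{eq:cover}
Rz=f(p,Y),\qquad|Y-Y_0(p)|^2=\varrho(p),\qquad I+s(p,Y)A_p\ge0,
\end{equation}
where the middle equation comes from \eqref{eq:square}.

The points $Rz$ for which $\varrho(p)=0$ lie in the image of the smooth map $p\mapsto f(p,Y_0(p))$. This image is $\cH^{n+1}$-null, since $\dim\Sigma=n$.

To treat the other points, identify $\R^2$ with $\mathbb C$. On the set where $\varrho(p)+u>0$, define
\[
F(p,\phi,u)=f\Big(p,\ Y_0(p)+\sqrt{\varrho(p)+u}\;e^{i\phi}\Big),\qquad\phi\in\R/2\pi\Z,
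\]
and put $F_0=F(\cdot,\cdot,0)$. Let $K$ be the set of pairs $(p,\phi)$ such that $\varrho(p)>0$ and $I+sA_p\ge0$, where $s$ is evaluated at $\big(p,Y_0(p)+\sqrt{\varrho(p)}\,e^{i\phi}\big)$. By \eqref{eq:cover}, the dilated set $R\,\Gamma_{v,t}$ is contained in $F_0(K)$, up to an $\cH^{n+1}$-null set.

\textbf{Step 3. The Jacobian of $F_0$.} The change of variables $(p,\phi,u)\mapsto(p,Y)$ fixes $p$. On each fiber it satisfies $dY_1\wedge dY_2=\frac12\,du\wedge d\phi$. Its Jacobian is therefore $1/2$, and \eqref{eq:Jf} gives
\begin{equation}\label{eq:JF}
J_{n+2}F=\tfrac12|\det(I+sA)|.
\end{equation}
By \eqref{eq:square}, we also have $|F|^2=R^2+u$. So at $u=0$ the unit vector $F/R$ is orthogonal to the image of $dF_0$, and
\[
\langle\partial_uF,F/R\rangle=\frac1{2R}.
\]
The distance from $\partial_uF$ to the image of $dF_0$ is thus at least $1/(2R)$. Consequently $J_{n+2}F\ge J_{n+1}F_0/(2R)$ at $u=0$. Together with \eqref{eq:JF}, this gives
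\[
J_{n+1}F_0\le R\,|\det(I+sA)|.
\]

On $K$, the symmetric matrix $I+sA$ is nonnegative, and its trace is $n$ because $\Sigma$ is minimal. By the arithmetic-geometric mean inequality, $0\le\det(I+sA)\le1$ there. The area formula now yields
\[
R^{n+1}\,\cH^{n+1}(\Gamma_{v,t})\le\int_KJ_{n+1}F_0\le2\pi R\,|\Sigma|.
\]
Since $R^{-n}=(1-t^2)^{n/2}$, the proposition follows.
\end{proof}

\subsection{No concentration of mass}

\begin{proof}[Proof of Proposition \ref{prop:noconc}]
The hypersurface $\Sigma$ is real analytic up to its boundary. Indeed, near a boundary point we can flatten the sphere by an inversion. Then $\Sigma$ becomes the graph of a smooth solution of an analytic elliptic equation with zero Neumann data, and \cite{Mo} applies.

It follows that $\widehat\Sigma$, the components of its complement, and the function $d$ are globally subanalytic. That is, they are definable in the o-minimal structure $\R_{\mathrm{an}}$ of \cite{DrM}. The point \eqref{eq:point} is a semialgebraic function of $(v,t,z)$. So the sets $\Gamma_{v,t}\subset\R^{n+3}$ form a definable family.

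In a definable family, the number of connected components of the members is uniformly bounded \cite[\S4]{DrM}. Hence there is a number $N$ such that every $\Gamma_{v,t}$ meets every affine $2$-plane in at most $N$ components. By Proposition \ref{prop:volume}, each $\Gamma_{v,t}$ has dimension at most $n+1$. It is therefore a finite union of submanifolds of dimension at most $n+1$, and it meets almost every $2$-plane in finitely many points, hence in at most $N$ points.

The $2$-planes that meet a ball of radius $r$ in $\R^{n+3}$ have invariant measure $C(n)r^{n+1}$. The Cauchy--Crofton formula \cite[3.2.26]{Fe} gives the claim.
\end{proof}

\section{Boundary blow-up}\label{sec:blowup}

\subsection{Preliminary result}
The next lemma is the only place where we use that $\Sigma$ is not an equatorial disk.

\begin{lem}\label{lem:slope}
There is a constant $\kappa\in[0,1)$ such that $|d(X)|\le\kappa|X|+1$ for all $X\in\R^{n+1}$.
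\end{lem}

\begin{proof}
Let $e$ be a unit vector. The function $\ell=\langle\cdot,e\rangle$ is harmonic on $\Sigma$. The outer conormal at $p\in\partial\Sigma$ is $p$, so
\[
\int_{\partial\Sigma}\ell=\int_\Sigma\Delta\ell=0.
\]
Suppose that $\ell\le0$ on $\partial\Sigma$. Then $\ell$ vanishes on $\partial\Sigma$. Since $\Sigma$ has no closed component, $\ell$ vanishes on $\Sigma$ by the maximum principle. So $\Sigma$ is the equatorial disk in $e^\perp$, which is excluded. By compactness,
\[
\delta:=\min_{|e|=1}\ \max_{p\in\partial\Sigma}\langle p,e\rangle>0.
\]

Given $X$, choose $p\in\partial\Sigma$ with $\langle X,p\rangle\ge\delta|X|$. The point $\langle X,p\rangle p$ is at distance at most $\sqrt{1-\delta^2}\,|X|$ from $X$. It is at distance at most $1$ from the ray $\{\rho p:\rho\ge1\}\subset\widehat\Sigma$. So $\kappa=\sqrt{1-\delta^2}$ works.
\end{proof}

\subsection{Continuity of the family}

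\begin{proof}[Proof of Proposition \ref{prop:cont}]
Let $(v_j,t_j)\to(v,t)$ in $Q$. By dominated convergence, it suffices to prove that the characteristic functions of $E_{v_j,t_j}$ converge to that of $E_{v,t}$ almost everywhere.

If $(v,t)$ is an interior point, they converge at every $z\notin\Gamma_{v,t}$, because $d$ is continuous. The set $\Gamma_{v,t}$ is null by Proposition \ref{prop:volume}.

Now let $(v,t)\in\partial Q$. The set $\{\langle v,z\rangle+t=0\}$ is null, and we fix $z$ outside it. Convergence at $z$ is clear along those $(v_j,t_j)$ that lie in $\partial Q$. So we may assume that every $(v_j,t_j)$ is an interior point. Let $(X_j,Y_j,T_j)$ be the corresponding points \eqref{eq:point}. By \eqref{eq:identities},
\[
T_j=\frac{\langle v_j,z\rangle+t_j}{\sqrt{(1-|v_j|^2)(1-t_j^2)}}.
\]
The denominator tends to zero. So $T_j\to\pm\infty$, with the sign of $\langle v,z\rangle+t$. Also $|X_j|\le1+|T_j|$ by \eqref{eq:identities}, and Lemma \ref{lem:slope} gives
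\[
|d(X_j)|\le\kappa|T_j|+2<|T_j|\qquad\text{for large }j.
\]
Thus for large $j$, we have $z\in E_{v_j,t_j}$ exactly when $\langle v,z\rangle+t>0$. This agrees with \eqref{eq:bdry}.
\end{proof}

\begin{rem}
For an equatorial disk, Proposition \ref{prop:volume} still holds but Proposition \ref{prop:cont} fails. Otherwise we would obtain an $(n+4)$-sweepout with masses at most $|\Sp^{n+1}|$, contradicting Proposition \ref{prop:width}.
\end{rem}

\section{The bounds on $\mu_n$}\label{sec:gap}

\subsection{Densities of free boundary varifolds}
For $|y|=1$, the vector field in the next proof is that of Brendle \cite{Br}. For $n=2$, the estimate at interior points is due to Volkmann \cite{Vo}.

\begin{lem}\label{lem:density}
If $V$ is a free boundary varifold and $y\in\spt\|V\|$, then
\[
\Theta^*(V,y)\le\frac{\|V\|(\overline{\B^{n+1}})}{|\B^n|}.
\]
\end{lem}

\begin{proof}
For $|w|\le1$, let
\[
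G_w(x)=\frac{|w|^2x-w}{\big(1-2\langle x,w\rangle+|x|^2|w|^2\big)^{n/2}}.
\]
Then $G_0=0$. For $w\ne0$, the field $G_w$ is a positive multiple of $(x-q)/|x-q|^n$, with $q=w/|w|^2$. For any point $q$ and any $n$-plane $P$,
\[
\dv_P\frac{x-q}{|x-q|^n}=\frac{n\,|(I-P)(x-q)|^2}{|x-q|^{n+2}}\ge0.
\]
Hence the vector field
\[
W(x)=\frac{x-y}{|x-y|^n}+G_y(x)+(n-2)\int_0^1G_{\tau y}(x)\,\frac{d\tau}\tau-x,
\]
which is smooth on $\overline{\B^{n+1}}\setminus\{y\}$, satisfies $\dv_PW\ge-n$.

We check that $W$ is tangent to the sphere. Let $|x|=1$, $x\ne y$, and put $D_\tau=|x-\tau y|^2$. Then
\[
\Big\langle x,\frac{x-y}{|x-y|^n}+G_y(x)\Big\rangle=D_1^{1-n/2},\qquad\frac{n-2}\tau\,\langle x,G_{\tau y}(x)\rangle=-\frac d{d\tau}D_\tau^{1-n/2}.
\]
Since $D_0=1$, these identities give $\langle x,W(x)\rangle=0$.

Put $a=1$ if $|y|<1$, and $a=2$ if $|y|=1$. We claim that
\begin{equation}\label{eq:pole}
W(x)=a\,\frac{x-y}{|x-y|^n}+o\big(|x-y|^{1-n}\big)\qquad\text{as }x\to y.
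\end{equation}
If $|y|<1$, the other terms of $W$ are bounded near $y$. If $|y|=1$, then $G_y(x)=(x-y)/|x-y|^n$ and $|G_{\tau y}(x)|/\tau=|\tau x-y|^{1-n}$. Moreover,
\[
|\tau x-y|^2\ge\tau|x-y|^2+(1-\tau)^2\qquad\text{for }|x|\le1.
\]
So $|x-y|^{n-1}|\tau x-y|^{1-n}$ is uniformly bounded, and it tends to $0$ as $x\to y$ for each $\tau<1$. Dominated convergence proves \eqref{eq:pole}.

Let $\chi$ be a smooth nondecreasing function with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. The first variation of $V$ vanishes on $\chi(|x-y|/r)\,W$. Therefore
\[
\int\frac1r\,\chi'\Big(\frac{|x-y|}r\Big)\frac{\langle P(x-y),W(x)\rangle}{|x-y|}\,dV(x,P)\le n\,\|V\|(\overline{\B^{n+1}}).
\]
Let $r\to0$ along a sequence for which the rescalings of $V$ converge to a tangent cone $C$. We have $Px=x$ for $C$-almost every $(x,P)$. By \eqref{eq:pole}, the left side converges to
\[
a\int\chi'(|x|)\,|x|^{1-n}\,d\|C\|(x)=a\,n\,|\B^n|\,\Theta(V,y).
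\]
Since $a\,\Theta(V,y)=\Theta^*(V,y)$, the lemma follows.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
A stationary integral cone with vertex at the origin restricts to a free boundary varifold, whose volume ratio is the density of the cone. Three half-hyperplanes meeting at angles $2\pi/3$ give $\mu_n\le3/2$. For $n\ge3$, the cones over the minimal Clifford hypersurfaces of $\Sp^n$ give $\mu_n\le c_{n-1}$. Hence $\mu_n\le\theta_{n-1}$.

For the lower bound, let $V$ be a non-flat free boundary varifold, and suppose that
\[
\|V\|(\overline{\B^{n+1}})<\theta_{n+1}|\B^n|.
\]
By Lemma \ref{lem:density}, we have $\Theta^*(V,y)<\theta_{n+1}\le\theta_{n-1}$ at every $y\in\spt\|V\|$. By Lemma \ref{lem:cones} with $m=n-1$, each cone $C^*$ in Theorem \ref{thm:allard} is a hyperplane of multiplicity one. So $V$ is a compact, smooth, properly embedded free boundary minimal hypersurface $\Sigma$, taken with multiplicity one. Since $V$ is non-flat, $\Sigma$ is not an equatorial disk.

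Theorem \ref{thm:family} and Proposition \ref{prop:width} with $m=n+1$ now give
\[
2\pi|\Sigma|\ge\omega_{n+4}(\Sp^{n+2})\ge\theta_{n+1}|\Sp^{n+1}|=2\pi\,\theta_{n+1}|\B^n|.
\]
This is a contradiction, so $\mu_n\ge\theta_{n+1}$. For $n=2$ and $n=3$, both bounds equal $3/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sqrt2}]
The inequality $\mu_n>\sqrt2$ and the expansion of $\mu_n$ follow from Theorem \ref{thm:bounds} and Lemma \ref{lem:cm}, since $\frac1{4(n\pm1)}=\frac1{4n}+O(n^{-2})$.

An immersed hypersurface $\Sigma$ as in the statement induces a non-flat free boundary varifold of mass $|\Sigma|$. Hence $|\Sigma|>\sqrt2\,|\B^n|$. The divergence theorem for the position vector gives $|\partial\Sigma|=n|\Sigma|$, and $|\Sp^{n-1}|=n|\B^n|$. This proves the last inequality.
\end{proof}

\end{document}
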